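\documentclass[11pt]{amsart}
\usepackage{a4wide,amssymb,amsmath,amsthm}

\theoremstyle{plain}
\newtheorem{Th}{Theorem}
\newtheorem*{Th*}{Theorem}
\newtheorem{Pro}{Proposition}
\theoremstyle{definition}
\newtheorem{defi}{Definition}
\theoremstyle{remark}
\newtheorem*{Rm}{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Sp}{\mathbb{S}}
\newcommand{\Hy}{\mathbb{H}}
\DeclareMathOperator{\sn}{sn}

\begin{document}

\title{ISOPERIMETRIC REGIONS IN PRODUCT SPACES}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the shape of the isoperimetric regions in $\Sp^2\times\Sp^2$, with arbitrary radii, and in $\R^2\times\Sp^n$ and $\Hy^2\times\Sp^n$ for all $n\geq2$. Each of them is either the product of a disc with a spherical factor or is bounded by a rotational hypersphere. Up to taking complements, a single critical volume separates the two kinds. The same two kinds are the only solutions in $\Sp^2\times\Sp^3$ and $\Sp^3\times\Sp^3$, and in $\R^3\times\Sp^n$ and $\Hy^3\times\Sp^n$ for $2\leq n\leq6$.
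\end{abstract}

\maketitle

\section{Introduction}

A basic question about hypersurfaces in product spaces is the isoperimetric problem, which asks for the regions of given volume with least boundary area. Its study in products of space forms goes back to Hsiang and Hsiang \cite{HH}. When one factor is a line or a circle, the equation of the rotational hypersurfaces of constant mean curvature has a first integral, and the problem was treated in \cite{HH}, \cite{P}, \cite{PR} and \cite{LEN}. This tool is missing in $M^m(c)\times\Sp^n$, where $M^m(c)$ is the simply connected space form of curvature $c$ and $m,n\geq2$, and there the answer has been known only for special volumes. Small solutions are nearly round balls \cite{MJ}, large solutions in $\R^m\times\Sp^n$ are products \cite{G}, \cite{RV}, and in a product of spheres a product region is optimal for half of the total volume \cite{BM}. Lower bounds for the other volumes are given in \cite{M2} and \cite{PeR1}, and the rotational hypersurfaces of $\R^m\times\Sp^n$ are studied in \cite{PeR2}. Symmetrization leaves three kinds of candidates: rotational spheres, products, and nonconstant graphs over a spherical factor, which are the analogues of Delaunay's unduloids. The third kind cannot be discarded on general grounds, since unduloids do solve the problem in $\R^m\times\Sp^1$ for some volumes when $m\geq9$ \cite{PR}.

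In this paper we exclude the third kind for $m=2$ and all $n\geq2$, and for $m=3$ and $2\leq n\leq6$, whatever the value of $c$. We work with the angle function defined by the product structure, as Dillen and Kowalczyk \cite{DK} do for surfaces in $M^2(c_1)\times M^2(c_2)$, and show that a stable monotone rotational graph over $\Sp^n$ has constant angle. It follows that only rotational spheres and products bound isoperimetric regions, in these dimensions if $c\leq0$, and for $m,n\in\{2,3\}$ if $c>0$. For $c\leq0$, and for every product of two round $2$-spheres, we also prove that the solutions pass from spheres to products at one critical volume. The spheres are given by an ordinary differential equation. We do not prove that there is only one optimal sphere for each volume, and we do not compute the critical volume.

\section{Preliminaries}

\subsection{Rotational hypersurfaces in $M^m(c)\times\Sp^n$.}

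Let $M=M^m(c)\times\Sp^n$, where $\Sp^n$ is the unit sphere and $m,n\geq2$, and put $p=m-1$ and $q=n-1$. Fix a point in each factor and let $x$ and $y$ be the distances to these points. A subset of $M$ is called rotational if it is invariant under the isotropy group $O(m)\times O(n)$. If $c>0$, the orbit space $\mathcal R$ is the rectangle $0\leq x\leq d=\pi/\sqrt c$, $0\leq y\leq\pi$. If $c\leq0$, it is the half-strip $x\geq0$, $0\leq y\leq\pi$. Let $\sn$ be the solution of $\sn''+c\sn=0$ with $\sn(0)=0$ and $\sn'(0)=1$, and write
\[
\alpha=\frac{\sn'x}{\sn x},\quad \beta=\cot y,\quad \mu=\alpha^2+c=\frac1{\sn^2x},\quad \nu=\beta^2+1,\quad \rho=\sn^px\,\sin^qy.
\]

A rotational hypersurface $\Sigma$ is given by a profile curve in $\mathcal R$. We write its unit normal as
\[
N=C\partial_x+S\partial_y,\qquad C=\cos\theta,\quad S=\sin\theta,
\]
and call $\theta$ the angle function. If $F$ is the product structure of $M$, then $\langle FN,N\rangle=\cos2\theta$. We parametrize the profile by arc length $s$, with
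\[
\dot x=-S,\qquad \dot y=C,\qquad \dot\theta=\kappa .
\]
The principal curvatures are $\kappa$, $\alpha C$ and $\beta S$, with multiplicities $1$, $p$ and $q$. The area element is a constant multiple of $\rho\,ds$, and the divergence of the tangent field $u\partial_s$ is
\[
\delta u=\rho^{-1}(\rho u)^{\cdot}=\dot u+(q\beta C-p\alpha S)u.
\]
Along the profile we have
\begin{equation}\label{der}
\dot\alpha=\mu S,\qquad \dot\beta=-\nu C,\qquad \dot\mu=2\alpha\mu S,\qquad \dot\nu=-2\beta\nu C.
\end{equation}
Assume that the mean curvature
\begin{equation}\label{H}
H=\kappa+p\alpha C+q\beta S
\end{equation}
is constant. Differentiation gives
\begin{equation}\label{codazzi}
\delta\kappa=SC(q\nu-p\mu).
\end{equation}
On rotational functions, the Jacobi operator and the index form are
\[
Lu=\delta\dot u+Wu,\qquad Q(u)=\int(\dot u^2-Wu^2)\rho\,ds,\qquad W=\kappa^2+p\mu C^2+q\nu S^2.
\]
From (\ref{codazzi}) we get
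\begin{equation}\label{LCS}
LC=p\mu C,\qquad LS=q\nu S.
\end{equation}

\subsection{Isoperimetric regions.}

Let $I(v)$ be the infimum of the perimeters of the subsets of $M$ of volume $v$. A set attaining it is an isoperimetric region. By its boundary we mean the support of its perimeter measure. We use the following standard facts, see \cite{M1}, \cite{Ri} and \cite{BCE}.

\begin{Th*}
Isoperimetric regions exist for all $0<v<|M|$, they are bounded, and $I$ is continuous. The boundary of an isoperimetric region is an analytic hypersurface of constant mean curvature outside a closed singular set of Hausdorff dimension at most $m+n-8$. Its tangent cones are area minimizing boundaries, and a point is regular if one of its tangent cones is a hyperplane. The boundary is stable: its index form is nonnegative on functions of mean zero with compact support in the regular part.
\end{Th*}

Moreover, a sequence of isoperimetric regions in a bounded set, with volumes tending to $v\in(0,|M|)$, has a subsequence converging to an isoperimetric region of volume $v$. This convergence, like the convergence to a tangent cone, is smooth near the regular points of the limit.

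We also need Schwarz symmetrization, see \cite{Ro} and \cite{MHH}. For a bounded set $E\subset M$ of finite perimeter and $b\in\Sp^n$, let $E_b\subset M^m(c)$ be the slice over $b$ and let $f(b)$ be its volume. Replacing the slices by concentric balls of volume $f(b)$ gives a set $E^*$ with the same volume and no larger perimeter. Let $J(w)$ be the boundary area of a ball of volume $w$ in $M^m(c)$, and let $N=(N_1,N_2)$ be the outer normal of $E$. Then $\nabla f=-\int_{\partial E_b}N_2/|N_1|$ almost everywhere. The coarea formula, Jensen's inequality and the isoperimetric inequality of $M^m(c)$ give
\begin{equation}\label{sym}
|\partial E|\geq\int_{\Sp^n}\int_{\partial E_b}\sqrt{1+\frac{|N_2|^2}{|N_1|^2}}\ \geq\int_{\Sp^n}\sqrt{J(f)^2+|\nabla f|^2}=:P(f).
\end{equation}
If equality holds, then for almost every $b$ the slice $E_b$ is a ball, possibly empty or full, and the vector $N_2/|N_1|$ is constant on $\partial E_b$. We have $|\partial E^*|=P(f)$ when $N_1\neq0$ almost everywhere on $\partial E^*$. The same statements hold with the two factors exchanged.

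\section{Monotone regions}

\begin{defi}
A rotational region is monotone if, together with the orbit $(x,y)$, it contains every orbit $(x',y')$ with $x'\leq x$ and $y'\leq y$.
\end{defi}

Symmetrizing an isoperimetric region in the first factor and then in the second produces a monotone isoperimetric region. We describe such regions and then show that nothing is lost in this process.

\subsection{The profile curve.}

The boundary of a monotone isoperimetric region meets the interior of $\mathcal R$ in a connected monotone curve. The singular set is rotational, and the orbits over the interior of $\mathcal R$ have codimension $2$ in $M$. Hence this curve is analytic. For the outer normal we have $0\leq\theta\leq\frac\pi2$. By (\ref{LCS}), each of $C$ and $S$ is either identically zero or positive in the interior of the curve. The curve starts on $y=0$ or $x=d$, and it ends on $x=0$ or $y=\pi$.

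Consider an end point on $y=0$ or $y=\pi$ that is not a corner. A tangent cone there is the product of $\R^{m-1}$ with an $O(n)$-invariant minimal cone in $\R\times\R^n$. The link of the latter consists of parallels of $\Sp^n$, of which only the equator is minimal. So the point is regular, and $S=0$ there. Unless $S\equiv0$, this zero is simple, because $LS=q\nu S$ has a regular singular point with exponents $1$ and $-q$. On the sides $x=0$ and $x=d$ the same is true for $C$. We call these ends regular.

At a corner of $\mathcal R$ no hyperplane is invariant under $O(m)\times O(n)$. An end at a corner is therefore singular and can occur only if $m+n\geq8$. The tangent cone is $\{(X,Y)\in\R^m\times\R^n : q|X|^2=p|Y|^2\}$, the only invariant minimal hypercone. Thus $\theta$ has a limit in $(0,\frac\pi2)$, and the distances to both sides are comparable to the distance $r$ to the corner. We call such an end conical.

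There are now three possibilities.
\begin{enumerate}
\item We have $\theta\equiv0$ or $\theta\equiv\frac\pi2$. The region is the product of a geodesic ball in one factor with the other factor, which must be compact. We call it a \emph{product region}.
\item The curve joins interior points of two adjacent sides. The boundary is then a \emph{rotational sphere}. If the sides are $y=0$ and $x=0$, then $xC+yS>0$, so the region is star-shaped in normal coordinates, and we call it a \emph{rotational ball}. Otherwise $c>0$ and the region is the complement of a rotational ball about the opposite corner.
\item The curve joins two opposite closed sides, and $0<\theta<\frac\pi2$ in its interior. If it runs from $y=0$ to $y=\pi$, we call the hypersurface an \emph{unduloid over $\Sp^n$}. For $c>0$ we define unduloids over $M^m(c)$ in the same way.
\end{enumerate}

\subsection{Equality in the symmetrization.}

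Let $E$ be an isoperimetric region and suppose that $E^*$ is congruent, by an isometry preserving the factors, to one of the regions above. If $N_1\equiv0$ on $\partial E^*$, then almost all slices are empty or full, and $E=E^*$. Otherwise $N_1\neq0$ almost everywhere on $\partial E^*$, and equality holds in (\ref{sym}).

Choose a regular point of $\partial E$ with $N_1\neq0$. Near it the slices of $\partial E$ are pieces of geodesic spheres, whose centre $o(b)$ and radius $\xi(b)$ depend smoothly on $b$. At the point of the slice that lies in the unit direction $e$ from $o(b)$, we have
\[
N_2/|N_1|=-(do)^Te-\nabla\xi .
\]
This is independent of $e$ on an open subset of $\Sp^{m-1}$, so $do=0$. Hence $\partial E$ has an open piece in common with a congruent copy $\Sigma'$ of $\partial E^*$, with the same outer normal. The regular part of $\Sigma'$ is connected, and it stays connected when the singular set of $\partial E$ is removed. By analytic continuation $\Sigma'\subset\partial E$. The areas are equal, so $\Sigma'=\partial E$.

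We apply this argument to the second symmetrization and then to the first, and arrive at the following statement.

\begin{Pro}\label{types}
Every isoperimetric region in $M$ is congruent to a monotone one. It is a product region, or it is bounded by a rotational sphere or by an unduloid.
\end{Pro}

\section{Instability results}

Throughout this section $\Sigma$ is an unduloid over $\Sp^n$, the curvature $c$ is arbitrary, and $p\in\{1,2\}$.

\subsection{The test function.}

By (\ref{H}), the function $\varphi=-\Delta_\Sigma x$ is given by
\[
\varphi=\delta S=HC-p\alpha .
\]
The second derivative of a solution is used as a test function in a similar way for thin films in \cite{LP}. The integrations by parts below are in the spirit of \cite{BE}. We introduce
\[
t=\tan\theta,\qquad \lambda=\frac\kappa S,\qquad \tau=\lambda-\beta,\qquad z=1+\tau^2,
\]
and note that
\begin{equation}\label{alg}
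2\lambda\tau-z=\lambda^2-\nu,\qquad z=\lambda^2-2\lambda\beta+\nu .
\end{equation}

We first check that no boundary terms occur. With $y$ as parameter we have $\kappa=dS/dy$ and $\tau=\frac{d}{dy}\log(S/\sin y)$. At a regular end $S$ has a simple zero, so $\tau$ is smooth there. Every function $u$ for which we integrate $\delta u$ is then bounded, while $\rho$ vanishes. At a conical end $t$ is bounded, $\alpha,\beta,\kappa,\tau$ are $O(r^{-1})$, and their derivatives are $O(r^{-2})$ by (\ref{der}) and (\ref{codazzi}). Our functions $u$ are then $O(r^{-3})$, while $\rho=O(r^{p+q})$ and $p+q\geq6$. In both cases all integrals converge and $\int\delta u\,\rho\,ds=0$. In particular $\varphi$ has mean zero.

By (\ref{der}) we have $L\alpha=\mu\varphi+2\alpha\mu S^2+W\alpha$. Together with (\ref{LCS}) this gives
\[
L\varphi=-p\alpha U,\qquad U=\kappa^2+S^2\bigl(q\nu+(2-p)\mu\bigr).
\]
Therefore
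\begin{equation}\label{Q}
Q(\varphi)=p\int\alpha U\,\delta S\,\rho\,ds=-p\int S(\alpha U)^{\cdot}\rho\,ds .
\end{equation}
From (\ref{der}) and (\ref{codazzi}) we compute
\[
\dot U=CS^2\bigl[4q\lambda-2q\beta z-4(p-1)\mu\lambda\bigr]+2\alpha S^3\bigl[p\lambda^2+(2-p)\mu\bigr],
\]
so that
\begin{multline}\label{integrand}
S(\alpha U)^{\cdot}=\alpha CS^3\bigl[4q\lambda-2q\beta z-4(p-1)\mu\lambda\bigr]\\
+S^4\bigl[\mu(\lambda^2+q\nu)+2p\alpha^2\lambda^2+(2-p)\mu(\mu+2\alpha^2)\bigr].
\end{multline}
The first term has no sign. We will remove it by adding divergences.

\subsection{A divergence identity.}

In terms of $\tau$, equation (\ref{codazzi}) reads
\begin{equation}\label{tau}
\dot\tau=p\alpha\kappa+C\Lambda,\qquad \Lambda=q+1-p\mu-(q+2)\beta\tau-\tau^2 .
\end{equation}
We differentiate once more and use $\dot\kappa-S\dot\tau=SC(\lambda^2-\nu)$. The terms in $\dot\tau$ cancel, and we find
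\begin{equation}\label{tau2}
S^{-2}\delta(S^2\dot\tau)=(q+2)\nu C^2\tau+S\kappa(p\mu-\Lambda)+p\alpha SC(\lambda^2-\nu-2\mu).
\end{equation}
For any function $\omega$, equation (\ref{codazzi}) also gives
\begin{equation}\label{omega}
\delta(tS^2\kappa\,\omega)=S^4\omega\bigl[(3+t^2)\lambda^2+q\nu-p\mu\bigr]+tS^3\lambda\dot\omega .
\end{equation}
Now put
\[
X_1=2S^2\tau\dot\tau+tS^2\kappa z,\qquad X_2=\alpha S^3z,\qquad X_3=\alpha\mu S^3 .
\]
To compute $\delta X_1$, substitute $S\Lambda=t(\dot\tau-p\alpha\kappa)$ in (\ref{tau2}) and take $\omega=z$ in (\ref{omega}). The two terms containing $t\kappa\tau\dot\tau$ cancel, and by (\ref{alg}) we are left with
\begin{multline}\label{X1}
\delta X_1=2p\alpha CS^3\tau(\lambda^2-\nu-2\mu)+2S^2\bigl[\dot\tau^2+(q+2)\nu C^2\tau^2\bigr]\\
+S^4\bigl[z\bigl((3+t^2)\lambda^2+q\nu\bigr)+p\mu(\lambda^2-\nu)+2p\alpha t\lambda^2\tau\bigr].
\end{multline}
From $\delta(\alpha S^3)=\alpha CS^3(3\lambda+q\beta)+S^4(\mu-p\alpha^2)$ and from (\ref{der}), (\ref{alg}) and (\ref{tau}) we obtain
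\begin{gather}
\delta X_2=\alpha CS^3\bigl[z(3\lambda+q\beta)+2\tau\Lambda\bigr]+S^4\bigl[\mu z+p\alpha^2(\lambda^2-\nu)\bigr],\label{X2}\\
\delta X_3=\alpha CS^3\mu(3\lambda+q\beta)+S^4\mu\bigl[\mu+(2-p)\alpha^2\bigr].\label{X3}
\end{gather}
Consider the combination
\[
K=(q+3)S(\alpha U)^{\cdot}+\frac qp\,\delta X_1-2q\,\delta X_2+4(p-1)\,\delta X_3,
\]
and collect the coefficient of $\alpha CS^3$ from (\ref{integrand}), (\ref{X1}), (\ref{X2}) and (\ref{X3}). The part that contains $\mu$ is
\[
4q\mu\tau\bigl[-(p-1)-1+p\bigr]=0.
\]
The remaining part is $2q$ times
\[
(q+3)(2\lambda-\beta z)+\tau(2\lambda\tau-z)-z(3\lambda+q\beta)-2\tau\bigl(q+1-(q+2)\beta\tau-\tau^2\bigr),
\]
which vanishes on substituting $\lambda=\tau+\beta$ and $z=1+\tau^2$. Hence
\begin{multline}\label{K}
K=\frac{2q}pS^2\bigl[\dot\tau^2+(q+2)\nu C^2\tau^2\bigr]
+S^4\Bigl\{\frac qp\,z\bigl[(3+t^2)\lambda^2+q\nu\bigr]+2q\alpha t\lambda^2\tau\\
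+\mu\bigl[(2\lambda+q\beta)^2+q^2-\lambda^2\bigr]+2p\alpha^2(3\lambda^2+q\nu)+\mu E_p\Bigr\},
\end{multline}
where $E_1=(q+3)(\mu+2\alpha^2)$ and $E_2=4\mu$.

\subsection{The sign of the second variation.}

Since $z\geq\tau^2$ and $\frac qpt^2\tau^2+2q\alpha t\tau\geq-pq\alpha^2$, equation (\ref{K}) implies
\[
K\geq S^4\bigl\{\bigl(p(6-q)\alpha^2-\mu\bigr)\lambda^2+\mu E_p\bigr\}.
\]
We add (\ref{omega}) for a function $\omega\geq0$. Then $\widetilde K=K+\delta(tS^2\kappa\omega)$ satisfies
\begin{equation}\label{final}
S^{-4}\widetilde K\geq\bigl(3\omega+p(6-q)\alpha^2-\mu\bigr)\lambda^2+\Bigl(\omega t^2\lambda^2+\frac{t\lambda\dot\omega}S\Bigr)+\mu(E_p-p\omega).
\end{equation}

\underline{Case 1: $p=1$}. Take $\omega=\frac q3(\mu+\alpha^2)$, so that $\dot\omega=\frac{4q}3\alpha\mu S$. The first bracket in (\ref{final}) equals $(q-1)\mu+6\alpha^2\geq0$. The second is at least
\[
\frac q3\mu(t^2\lambda^2+4\alpha t\lambda)\geq-\frac{4q}3\mu\alpha^2 .
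\]
Thus
\[
S^{-4}\widetilde K\geq\Bigl(\frac{2q}3+3\Bigr)\mu^2+\Bigl(\frac q3+6\Bigr)\mu\alpha^2\geq3\mu^2 .
\]

\underline{Case 2: $p=2$ and $q\leq5$}. Take the constant $\omega=\frac13\max(c,0)$, which is at most $\frac13\mu$. The first bracket is at least $3\omega+\alpha^2-c\geq0$, and the second is nonnegative. Thus $S^{-4}\widetilde K\geq(4-\frac23)\mu^2\geq3\mu^2$.

The function $\widetilde K$ differs from $(q+3)S(\alpha U)^{\cdot}$ by a divergence. In both cases (\ref{Q}) therefore gives
\[
Q(\varphi)\leq-\frac{3p}{q+3}\int\mu^2S^4\rho\,ds<0 .
\]
If $\Sigma$ has a conical end, we replace $\varphi$ by $\delta(\chi S)$, where $\chi$ is a standard cut-off function that vanishes for $r\leq\varepsilon$ and equals $1$ for $r\geq2\varepsilon$. The new function has mean zero and compact support in the regular part, and $Q$ changes by $O(\varepsilon^{p+q-3})$. This proves the next proposition.

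\begin{Pro}\label{unstable}
Suppose that $m=2$, or that $m=3$ and $n\leq6$. Then, for every $c\in\R$, all unduloids over $\Sp^n$ in $M^m(c)\times\Sp^n$ are unstable.
\end{Pro}

\section{Main Theorems}

We first list the regions that can occur, and afterwards decide for which volumes they occur.

\begin{Th}\label{class}
Let $M$ be one of the following spaces, with factors of arbitrary constant curvature of the indicated sign:
\begin{enumerate}
\item $\R^2\times\Sp^n$ or $\Hy^2\times\Sp^n$ with $n\geq2$;
\item $\R^3\times\Sp^n$ or $\Hy^3\times\Sp^n$ with $2\leq n\leq6$;
\item $\Sp^2\times\Sp^2$, $\Sp^2\times\Sp^3$ or $\Sp^3\times\Sp^3$.
\end{enumerate}
Then every isoperimetric region in $M$ either is the product of a geodesic ball in one factor with the other factor, or is bounded by a rotational sphere of constant mean curvature. In particular its boundary is smooth.
\end{Th}

\begin{proof}
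After scaling, the second factor is the unit sphere. By Proposition \ref{types} we only have to exclude unduloids. Those over $\Sp^n$ are unstable by Proposition \ref{unstable}. Those over the first factor occur only in (3), and there Proposition \ref{unstable} applies after exchanging the factors and scaling again.
\end{proof}

We turn to the noncompact spaces of this list.

\begin{Th}\label{noncompact}
Let $M$ be one of the spaces (1) or (2) of Theorem \ref{class}. There is a volume $v_0\in(0,\infty)$ such that
\begin{enumerate}
\item for $v<v_0$ every isoperimetric region is a rotational ball;
\item for $v>v_0$ the isoperimetric regions are exactly the products of a geodesic ball with $\Sp^n$;
\item for $v=v_0$ both kinds occur.
\end{enumerate}
\end{Th}

\begin{proof}
We divide all volumes and areas in $M$ by $|\Sp^n|$, so that integrals over $\Sp^n$ become averages. A product region of volume $v$ then has perimeter $J(v)$. A rotational ball has volume $\int f$ and perimeter $P(f)$, where $f$ is Lipschitz and not constant. Let $v_0$ be the supremum of the volumes of the isoperimetric rotational balls. Small geodesic balls of $M$ have less perimeter than product regions of the same volume, so $v_0>0$.

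If $w$ is the volume of the ball of radius $x$ in $M^m(c)$, then $J'(w)=p\alpha$ and
\[
wJ''(w)=-\frac{p}{\sn^{p+2}x}\int_0^x\sn^p .
\]
This is negative. It is also strictly increasing, because $\sn'$ is nondecreasing and hence $(p+1)\sn'x\int_0^x\sn^p\geq\sn^{p+1}x$. For $0<a<1$ the function $\Theta(w)=J(aw)/a-J(w)$ is therefore nonnegative and strictly concave. Let $f$ belong to an isoperimetric ball of volume $v$. By the triangle inequality and Jensen's inequality,
\[
\frac{P(af)}a=\int\sqrt{\bigl(J(f)+\Theta(f)\bigr)^2+|\nabla f|^2}\leq P(f)+\int\Theta(f)<J(v)+\Theta(v)=\frac{J(av)}a .
\]
So $I<J$ on $(0,v_0)$, and Theorem \ref{class} gives (1) and (2).

Next we show that $v_0$ is finite. Consider an isoperimetric ball of volume $v$ whose profile starts at $(x_0,0)$. At this point $\kappa\geq0$ and $H=n\kappa+p\alpha(x_0)$, so $H>0$. The deformation $f\mapsto af$ is induced by the flow of a smooth radial vector field on $M^m(c)$, and $P(af)\leq aP(f)$ for $a\geq1$ by the concavity of $J$. The first variation formula gives $Hv\leq P(f)$. Hence
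\begin{equation}\label{Hbound}
0<H\leq J(v)/v .
\end{equation}
Suppose that $v$ can be arbitrarily large, and put $h=p\sqrt{-c}$. As $v\to\infty$ we have $x_0\to\infty$ and $H\leq h+\varepsilon$ with $\varepsilon\to0^+$. Take $y$ as parameter, so that $dx/dy=-\tan\theta$. Since $p\alpha\geq h$ and $1-C\leq S\tan\theta$, equation (\ref{H}) gives
\[
\frac d{dy}(S\sin^qy)=(H-p\alpha C)\sin^qy\leq\Bigl(\varepsilon-hS\frac{dx}{dy}\Bigr)\sin^qy .
\]
We multiply by $e^{hx}$ and integrate. On the initial arc $\gamma$ of the profile, on which $x$ decreases from $x_0$ to $x_0-1$, we get
\[
S\leq\frac{\varepsilon e^h}{\sin^qy}\int_0^y\sin^q .
\]
Fix $\eta\in(0,1)$. For large $v$ we have $x_0\geq2$, and $x$ decreases by less than $\frac12$ on the part of $\gamma$ where $y\leq\pi-\eta$. The rest of $\gamma$ lies in $y>\pi-\eta$, has length at most $2$, and satisfies $\int S\,ds\geq\frac12$. There $\kappa\geq qS\cot\eta-p\alpha(1)$ by (\ref{H}). So $\theta$ increases by at least $\frac q2\cot\eta-2p\alpha(1)$. For small $\eta$ this exceeds $\frac\pi2$, which is impossible. Thus $v_0<\infty$.

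Finally, $I(v_0)=J(v_0)$ by continuity. Take isoperimetric balls whose volumes increase to $v_0$. Their boundaries are connected, with bounded area and, by (\ref{Hbound}), bounded mean curvature. By the monotonicity formula their diameters are bounded. A subsequence converges to an isoperimetric region of volume $v_0$, whose boundary is smooth by Theorem \ref{class}. The convergence is therefore smooth and the limit is bounded by a sphere. This proves (3).
\end{proof}

For a product of two $2$-spheres we need the following inequality of Barthe and Maurey \cite{BM}. Let $\Phi$ be the standard normal distribution function and $\mathcal U=\Phi'\circ\Phi^{-1}$. For every Lipschitz function $f:\Sp^2\to[0,1]$ we have, with respect to the uniform probability measure,
\begin{equation}\label{bobkov}
\mathcal U\Bigl(\int f\Bigr)\leq\int\sqrt{\mathcal U(f)^2+\tfrac2\pi|\nabla f|^2}.
\end{equation}

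\begin{Th}\label{compact}
Let $M=\Sp^2(c_1)\times\Sp^2(c_2)$, with curvatures $0<c_1\leq c_2$, and measure volumes as fractions of $|M|$. There is a number $v_0\in(0,\frac12)$ such that
\begin{enumerate}
\item for $v<v_0$ and for $v>1-v_0$ every isoperimetric region is bounded by a rotational $3$-sphere;
\item for $v_0<v<1-v_0$ the isoperimetric regions are, up to congruence, exactly the products $D\times\Sp^2(c_2)$, where $D$ is a geodesic disc in $\Sp^2(c_1)$;
\item for $v=v_0$ and $v=1-v_0$ both kinds occur.
\end{enumerate}
\end{Th}

\begin{proof}
We may assume that $c_2=1$ and $c_1=c\leq1$. We normalize the measures of both factors to have mass $1$, and normalize perimeters accordingly. Then $J(v)=\sqrt{cv(1-v)}$ is the perimeter of $D\times\Sp^2$. The other product regions have perimeter $J(v)/\sqrt c$, so they are not isoperimetric if $c<1$, and they are congruent to $D\times\Sp^2$ if $c=1$. Thus $I\leq J$, and by Theorem \ref{class} all solutions are bounded by spheres wherever $I<J$. Both $I$ and $J$ are symmetric about $\frac12$.

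Let $f$ belong to a rotational ball. Then $0<\max f<1$, and $f$ vanishes on a disc. On the support of $f$ the function $|\nabla f|$ is a constant multiple of $\sn x\tan\theta$. Since $C$ has a simple zero at $x=0$, the function $f$ is Lipschitz, and $|\nabla f|$ has a positive limit at the boundary of the support.

We first consider $v=\frac12$. Comparing the Gaussian measures of a square and of its circumscribed disc gives $(2\Phi(u)-1)^2<1-e^{-u^2}$ for $u\neq0$. This means that $w(1-w)>\frac\pi2\,\mathcal U(w)^2$ for $w\neq0,\frac12,1$. If $\int f=\frac12$, then (\ref{bobkov}) and $c\leq1$ yield
\[
P(f)>\sqrt{\frac{\pi c}2}\int\sqrt{\mathcal U(f)^2+\tfrac2\pi|\nabla f|^2}\geq\frac{\sqrt c}2=J(\tfrac12).
\]
So no sphere bounds a solution of volume $\frac12$, and $I(\frac12)=J(\frac12)$.

Next we claim that $I/J$ has no local minimum, strict or not, at a volume $v$ for which some solution is bounded by a sphere. As in \cite{BP}, we bound $I$ from above by deforming a solution. Passing to the complement if necessary, we may assume that it is a rotational ball. For $a$ near $1$ put
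\[
e=|\nabla f|^2-cf^2,\qquad u=cf+ae,\qquad g(a)=\frac{P(af)^2}a=\Bigl(\int\sqrt u\Bigr)^2 .
\]
The integrals are taken over $\{f>0\}$, where $u$ is bounded away from zero. By the Cauchy--Schwarz inequality,
\[
2g''(a)=\Bigl(\int eu^{-1/2}\Bigr)^2-\int u^{1/2}\int e^2u^{-3/2}<0 .
\]
The inequality is strict because $e/u$ is negative at the maximum of $f$ and positive near the boundary of its support. If $I/J$ had a local minimum with value $k$ at $v$, then $g(a)-k^2J(av)^2/a$ would be nonnegative near $a=1$ and zero at $a=1$. But $J(av)^2/a$ is affine in $a$, so this function is strictly concave. The claim follows.

If $I=J$ at two volumes and $I<J$ somewhere between them, then $I/J$ has a local minimum with value less than $1$, contrary to the claim. Hence $\{I=J\}$ is an interval. It is symmetric, it is closed in $(0,1)$, and it does not contain small volumes. So it equals $[v_0,1-v_0]$ with $0<v_0\leq\frac12$, which gives (1). Every interior point of this interval is a local minimum of $I/J$, so the claim also gives (2). A sequence of solutions whose volumes increase to $v_0$ has a smoothly convergent subsequence, and its limit is bounded by a sphere. This gives (3), and it shows that $v_0\neq\frac12$.
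\end{proof}

\begin{Rm}
Petean and Ruiz \cite{PeR2} show that $\Sp^{m-1}\times\Sp^n\subset\R^m\times\Sp^n$ is unstable when the first factor has radius less than $\sqrt{(m-1)/n}$, and they state as a consequence that the solutions of volume less than $2\pi^2$ in $\R^2\times\Sp^2$ are balls. This agrees with Theorem \ref{noncompact} and gives $v_0\geq2\pi^2$ in that space. Theorems \ref{noncompact} and \ref{compact} correspond to Pedrosa's theorem \cite{P} that the transition in $\R\times\Sp^2$ takes place exactly once. In that case the spheres are known explicitly. Here it remains open whether the optimal sphere is unique for each $v\leq v_0$. In Theorem \ref{compact} we also leave open whether the ball is the smaller of the two regions bounded by this sphere for all such $v$, as it is for small $v$ by \cite{MJ}.
\end{Rm}

\end{document}
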